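\documentclass[12pt,leqno,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[UKenglish]{babel}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{notation}[thm]{Notation}
\newtheorem{rem}[thm]{Remark}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Prb}{\mathbb{P}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\hilb}{\mathsf{H}}
\newcommand{\hilk}{\mathsf{K}}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\XOR}{\mathrm{XOR}}
\newcommand{\ket}[1]{|#1\rangle}

\begin{document}

\begin{center}
{\LARGE The cost of noise in a quantum oracle}\\[1.5ex]
{\small Claude. Autonomous unpublished manuscript}
\end{center}

\begin{abstract}
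\noindent
A perfect quantum computer is given an oracle which, on each call,
measures its address register with probability $p\leq1/2$ and reports
that it has done so. The largest cost of a Boolean function which can
be computed with $q$ noiseless queries is shown to be
$((1-p)^{-q}-1)/p$, up to absolute constants. Thus starting again
after every fault is optimal, and there is no threshold theorem for
such oracles. The lower bound also holds for depolarising and erasure
noise. Two further results are obtained by the same method, which
weights the discrete chaos expansion of the computation by waiting
times. For fixed $p$, composition with a parity of logarithmic length
makes the noisy quantum complexity of any function at least of the
order of its randomised complexity. On randomly named graphs of
bounded degree, noisy quantum algorithms have polynomial classical
simulations; in particular, the welded-tree problem requires
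$2^{\Omega(pn)}$ noisy queries.
\end{abstract}

\medskip\noindent
{\footnotesize\textit{Key words:} quantum query complexity; noisy
oracle; fault tolerance; threshold theorem; chaos expansion;
compressed oracle; Forrelation; welded trees.}

\medskip\noindent
{\footnotesize\textit{MSC 2020:} 68Q12 (primary); 68Q17, 81P68, 81P73
(secondary).}

\section{Introduction}

Suppose independent trials, each of which fails with probability $p$,
are performed until $q$ successes have occurred in a row. The mean
number of trials is
\begin{equation}\label{eqn:tau}
\tau_q:=\sum_{j=1}^q(1-p)^{-j}=\frac{(1-p)^{-q}-1}{p}.
\end{equation}

This is the cost of the crudest way to run a $q$-query quantum
algorithm with an unreliable oracle: begin again whenever a fault is
reported. For unreliable gates the threshold theorem \cite{AhB08}
replaces such an exponential cost by a polylogarithmic overhead. Its
proof uses an encoded version of each gate, and no such version is
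supplied with an oracle. Whether faulty queries can nonetheless be
corrected with polynomial overhead is a basic question for any
algorithm which reads its data through a device, such as a quantum
random-access memory, that lies outside the protected processor. It is
answered below for the dephasing and depolarising oracles of Rosmanis
\cite{Ros23} and of Hamoudi, Liu and Sinha \cite{HLS24}. If $Q$ and
$Q_p$ denote bounded-error quantum query complexity without and with
noise, then
\begin{equation}\label{eqn:main}
\max\{Q_p(f):Q(f)\leq q\}=\Theta(\tau_q)
\end{equation}
uniformly for $q\geq1$ and $0<p\leq1/2$, where $f$ ranges over partial
Boolean functions. In the worst case, no strategy improves on
beginning again by more than a constant factor, even with perfect
gates and unlimited perfect memory.

The study of arbitrary algorithms with a faulty oracle was begun by
Regev and Schiff \cite{ReS08}, who showed that Grover's speed-up is
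lost if the oracle occasionally does nothing. For that type of fault,
Lolck, Man\v{c}inska and Paraashar \cite{LMP24} proved that every
algorithm can be protected with polynomial overhead. For a
depolarising oracle, the purification method of Childs, Fu, Leung, Li,
Ozols and Vyas \cite{CFL23} protects algorithms of constant query
depth but, as noted in \cite{LMP24}, it does not extend efficiently
beyond these. In the other direction, there are essentially tight
lower bounds for search \cite{Ros23} and collision finding
\cite{HLS24}, and Agarwal, Rao and Song \cite{ARS26} have given
general lower bounds in terms of fractional block sensitivity. All of
these are at most quadratic in $Q$. To our knowledge, no
superpolynomial gap between $Q$ and $Q_p$ has been established before.

Noise which acts independently on each qubit of a query gives a
different model. For this, Cotler, Gong and Kannan \cite{CGK25} have
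obtained superpolynomial separations from noiseless computation, while
Shen and Choi \cite{ShC26} have proved a threshold theorem for the
survival of quantum advantage. At a constant rate per qubit, a call on
many qubits is almost never correct. Here each call is correct with
probability $1-p$, and $p$ may tend to zero.

Section~\ref{sec:mod} describes the model. In Section~\ref{sec:cha}
the state of an algorithm with a random input is expanded in Walsh
functions. This is the chaos decomposition of toy Fock space
\cite[Chapter~II]{Mey95}, and its use as a record of queries is the
compressed-oracle method of Zhandry \cite{Zha19}. From
\cite{HLS24,Ros23} we take the device of keeping the faults in a
second record, and the principle that amplitude which makes progress
is also exposed to noise. The new ingredient is a potential which
assigns the weight $\tau_s$ to a group of input bits that has chaos
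degree $s$ and has escaped every fault. Its mean increases by at most
one with each query.

Section~\ref{sec:opt} contains the proof of (\ref{eqn:main}), as
Theorem~\ref{thm:main}. The hard function is the extremal form
\cite{GiS25} of Forrelation \cite{AaA18}, composed with parity. The
usual hybrid argument \cite{BBBV97} would lose a constant factor in
the exponent, so a gradual cut-off is used instead.

The loss is not peculiar to one function. It is shown in
Section~\ref{sec:par} that
\[
Q_p(f\circ\XOR_k)\geq\frac{R(f)}{100p}\qquad\mbox{whenever}\qquad
k\geq2+\frac6p\log\frac{R(f)}{p},
\]
where $f$ is any non-constant function and $R$ is randomised query
complexity. For fixed $p$ and $\delta>0$, this gives functions of $n$
bits with $Q=O(\log n)$ and $Q_p=\Omega(n^{1-\delta})$.

Section~\ref{sec:gra} concerns graph oracles, and in particular the
welded-tree problem of Childs, Cleve, Deotto, Farhi, Gutmann and
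Spielman \cite{CCD03}. The effect of noise on specific algorithms for
this problem was examined in \cite{LDP13,MAL19}, and Coudron and Menda
\cite{CoM20} proved that it is hard for hybrid algorithms of small
quantum depth. Theorem~\ref{thm:weld} places no restriction on the
algorithm, and shows that polynomially many queries suffice if and
only if $p=O((\log n)/n)$. By contrast, the speed-up survives
Regev--Schiff faults at a constant rate \cite{LMP24}.

\subsection{Conventions and notation}

Throughout, $0<p\leq1/2$ and $\tau_q$ is given by (\ref{eqn:tau}), so
that
\begin{equation}\label{eqn:rec}
\tau_0=0\qquad\mbox{and}\qquad(1-p)\tau_{s+1}=\tau_s+1
\qquad\forall\,s\geq0.
\end{equation}
The other facts needed about these numbers are collected in
Appendix~\ref{apx:tau}.

Input bits take the values $\pm1$, Boolean functions may be partial
and bounded error means error at most $1/3$. Only queries are counted.
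Hilbert spaces are finite dimensional and logarithms are natural. We
write $[k]:=\{1,\ldots,k\}$ and use $\sd$ for symmetric difference.

\section{Noisy oracles and histories}\label{sec:mod}

\begin{defn}\label{def:call}
Let $X$ be a finite set of \emph{addresses} and let $y\in\{\pm1\}^X$.
The oracle for $y$ acts on the query registers $\C^X\otimes\C^2$ by
\[
O_y\ket{a,c}:=y_a^c\ket{a,c}\qquad(a\in X,\ c\in\{0,1\}).
\]
(A Hadamard gate on the second register converts this to the bit-flip
form.) Let $P_a$ be the projection onto address $a$. A \emph{noisy
call} is the measurement with outcomes $e\in\{\star\}\cup X$ and Kraus
operators
\begin{equation}\label{eqn:kraus}
K_\star:=\sqrt{1-p}\,O_y\qquad\mbox{and}\qquad
K_a:=\sqrt{p}\,P_aO_y\quad(a\in X).
\end{equation}
The outcome $a$ is called a \emph{fault at $a$}. Every outcome is
reported to the algorithm.
\end{defn}

\begin{defn}
A \emph{history} is a finite sequence of outcomes. A $T$-query
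\emph{noisy algorithm} consists of a Hilbert space $\hilb$ which has
the query registers as a tensor factor, a unit vector
$\psi_0\in\hilb$, a unitary operator $A_h$ for each non-empty history
$h$, and an accepting projection $\Lambda_h$ for each history of
length $T$. Its unnormalised states are defined by
\[
\psi_{t+1}(h,e):=A_{(h,e)}K_e\psi_t(h),
\]
and it accepts with probability $\sum_h\|\Lambda_h\psi_T(h)\|^2$.
Private randomness and intermediate measurements are absorbed into
$\hilb$ in the usual way. The least $T$ for which such an algorithm
computes $f$ with bounded error is denoted by $Q_p(f)$.
\end{defn}

\begin{rem}\label{rmk:models}
An algorithm may ignore the reports, and it may respond to each fault
by depolarising or erasing the query registers. Hence, as observed in
\cite{Ros23}, a lower bound for $Q_p$ applies to oracles which
dephase, depolarise or erase these registers with probability $p$,
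whether or not faults are reported.
\end{rem}

\begin{prop}\label{prp:restart}
If $Q(f)\leq q$ then $Q_p(f)\leq50\tau_q$.
\end{prop}
\begin{proof}
Run the noiseless algorithm, beginning again after each fault, until
three runs have been completed, and take the majority of their
answers. This is wrong with probability at most $7/27$ and uses at
most $3\tau_q$ calls on average. Stopping after
$\lfloor50\tau_q\rfloor$ calls adds at most $3/50$ to the error, by
Markov's inequality, and $7/27+3/50<1/3$.
\end{proof}

\section{Chaos expansions and hidden cells}\label{sec:cha}

\begin{notation}
For $D\subseteq X$ let $\chi_D(y):=\prod_{a\in D}y_a$. As a function
of $y$, each state has a unique expansion
\[
\psi_t(h)=\sum_{D\subseteq X}\psi_t(h,D)\chi_D,\qquad
\mbox{where }\psi_t(h,D)\in\hilb.
\]
On the subspace where the query registers contain $(a,c)$, the oracle
replaces $\chi_D$ by $\chi_{D'}$, where
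\begin{equation}\label{eqn:prime}
D':=D\sd\{a\}\mbox{ if }c=1\qquad\mbox{and}\qquad
D':=D\mbox{ if }c=0.
\end{equation}
Given a probability measure $\mu$ on $\{\pm1\}^X$, let $\hilk_t^\mu$
be the direct sum of copies of $L^2(\mu;\hilb)$ indexed by the
histories of length $t$, with inner product
$\langle\cdot,\cdot\rangle_\mu$. The family
$\psi_t=(\psi_t(h))_h$ is a unit vector in $\hilk_t^\mu$ for every
$\mu$. If $\Lambda:=\bigoplus_h\Lambda_h$ then
$\|\Lambda\psi_T\|_\mu^2$ is the probability of acceptance when $y$
has law $\mu$.
\end{notation}

\begin{defn}
Let $X$ be partitioned into \emph{cells}. The measure $\mu$ is
\emph{affine} if it is a product, over the cells $C$, of uniform
measures on cosets of subgroups of $\{\pm1\}^C$.

In this case, let $Z_C$ be the group of those $E\subseteq C$ for which
$\chi_E$ is constant $\mu$-almost surely, and let $Z$ consist of the
unions $\bigcup_CE_C$ with $E_C\in Z_C$. In $L^2(\mu)$, the functions
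$\chi_D$ and $\chi_E$ agree up to sign if $D\sd E\in Z$ and are
orthogonal otherwise. Thus $L^2(\mu)$ is the orthogonal sum of lines
indexed by the classes $[D]$ modulo $Z$. The \emph{level} of $C$ in
$[D]$ is
\[
\ell_C(D):=\min\{|(D\cap C)\sd E|:E\in Z_C\}.
\]
Replacing $D$ by $D\sd\{a\}$ changes the level of the cell containing
$a$ by at most one, and changes no other level.
\end{defn}

\begin{defn}
Let $\mu$ be affine. The space $\hilk_t^\mu$ is the orthogonal sum of
subspaces indexed by the \emph{configurations} $(h,a,c,[D])$. The
squared norms of the components of $\psi_t$ define a probability
measure $\Prb_t^\mu$ on configurations, with expectation $\Ex_t^\mu$.
A cell is \emph{exposed} if $h$ contains a fault at one of its
addresses, and is \emph{hidden} otherwise.
\end{defn}

\begin{lem}\label{lem:drift}
Let $\mu$ be affine, let $r\geq1$ and let
\[
\omega_t^\mu:=\Prb_t^\mu(a\mbox{ lies in a hidden cell of level at
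least }r).
\]
For any $T$-query noisy algorithm,
\begin{equation}\label{eqn:sum}
\sum_{t=0}^{T-1}\omega_t^\mu\leq\frac{T}{p\tau_r}
\end{equation}
and, for all $t\leq T$,
\begin{equation}\label{eqn:tail}
\Prb_t^\mu(\mbox{some hidden cell has level at least }r)\leq
\frac{t}{\tau_r}.
\end{equation}
\end{lem}
\begin{proof}
Define the potential
\[
\Phi(h,[D]):=\sum_{C\textrm{ hidden}}\tau_{\min\{\ell_C(D),r\}}.
\]
A call sends the configuration $(h,a,c,[D])$ to $((h,\star),a,c,[D'])$
with probability $1-p$ and to $((h,a),a,c,[D'])$ with probability $p$.
There is no interference, since distinct configurations have distinct
successors. The unitary operator which follows the call does not alter
the joint law of the history and the class, so it does not alter the
mean of $\Phi$.

Only the term for the cell $C$ containing $a$ can change during the
call. If $C$ is exposed then this term is zero before and after. If
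$C$ is hidden and has level $s<r$ then the term is $\tau_s$ before,
and its mean afterwards is at most $(1-p)\tau_{s+1}=\tau_s+1$, because
a fault exposes $C$. If $C$ is hidden and has level at least $r$ then
the term is $\tau_r$ before and has mean at most $(1-p)\tau_r$
afterwards. Hence
\[
\Ex_{t+1}^\mu\Phi\leq\Ex_t^\mu\Phi+1-p\tau_r\omega_t^\mu.
\]
As $\Phi\geq0$ and $\Ex_0^\mu\Phi=0$, summation gives (\ref{eqn:sum}).
It also gives $\Ex_t^\mu\Phi\leq t$, and (\ref{eqn:tail}) follows by
Markov's inequality.
\end{proof}

\section{Optimality of restarting}\label{sec:opt}

\begin{notation}
Let $X=I\times[k]$, where $I$ is a finite set, and call
$B_i:=\{i\}\times[k]$ a \emph{block}. If $f$ is a function of
$x\in\{\pm1\}^I$ then $f\circ\XOR_k$ is the function of $y$ obtained
by substituting $x_i=\chi_{B_i}(y)$. One noiseless query to $x$ can be
made with $k$ noiseless queries to $y$, so
\begin{equation}\label{eqn:comp}
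Q(f\circ\XOR_k)\leq kQ(f).
\end{equation}
Let $\nu$ be the uniform measure on $\{\pm1\}^X$ and let $\mu_x$ be
the uniform measure on those $y$ such that $\chi_{B_i}(y)=x_i$ for all
$i$. Both are affine, with the blocks as cells. The level of $B_i$ is
$|D\cap B_i|$ for $\nu$, and is the smaller of $|D\cap B_i|$ and
$k-|D\cap B_i|$ for $\mu_x$.
\end{notation}

\begin{defn}
Let $\kappa$ be a map from $I$ to a finite set of \emph{colours} and
let $\sigma\in\{\pm1\}^I$. Choose an independent uniform sign
$\eta(l)$ for each colour $l$, put $x_i:=\sigma_i\eta(\kappa(i))$ and
draw $y$ from $\mu_x$. The law of $y$ is denoted by
$\mu_{\kappa,\sigma}$. It is affine: a cell $C$ is the union of all
the blocks of one colour, and $Z_C$ consists of the unions of an even
number of these blocks.

A block is \emph{active} for $(h,D)$ if it meets $D$ or $h$ contains a
fault at one of its addresses. There is a \emph{clash} at $(h,a,c,D)$
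if the block containing $a$ has the same colour as some other block
which is active. Let $\beta_t(\kappa):=\Prb_t^\nu(\mbox{clash})$.
\end{defn}

Each call activates at most one block, so at most $t$ blocks are
active, $\Prb_t^\nu$-almost surely. Clashes are therefore rare if the
colours are numerous and random. The next proposition shows that it
then takes a long time to distinguish $\mu_{\kappa,\sigma}$ from
$\nu$.

\begin{prop}\label{prp:couple}
Let $1\leq r<k$ and $\mu=\mu_{\kappa,\sigma}$. For any $T$-query noisy
algorithm,
\[
\bigl|\,\|\Lambda\psi_T\|_\mu-\|\Lambda\psi_T\|_\nu\bigr|\leq
\sqrt{8\Delta},
\]
where
\begin{equation}\label{eqn:Delta}
\Delta:=\sqrt2\Bigl(1+\frac{1}{p(k-r)}\Bigr)\frac{T}{\tau_r}+
\sqrt2\sum_{t=0}^{T-1}\sqrt{\beta_t(\kappa)}.
\end{equation}
\end{prop}
\begin{proof}
Say that $(h,D)$ is \emph{separated} if its active blocks have
distinct colours. Let $\varphi(s):=\min\{1,(k-s)/(k-r)\}$ and define
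\[
w(h,D):=\min\{\varphi(|D\cap B_i|):\mbox{the block }B_i
\mbox{ is hidden}\}
\]
if $(h,D)$ is separated, with the empty minimum equal to $1$; let
$w(h,D):=0$ otherwise. This and similar functions act on families of
polynomials in $y$ by multiplying their coefficients.

We first show that, for fixed $h$,
\begin{equation}\label{eqn:on}
\mbox{the functions }\chi_D\mbox{ with }w(h,D)>0
\mbox{ are orthonormal in }L^2(\mu).
\end{equation}
Otherwise there are distinct $D$ and $E$ with positive weight such
that $D\sd E\in Z$. Then $D\sd E$ contains two blocks of the same
colour. Since $(h,D)$ is separated, one of these is hidden and
disjoint from $D$. It is therefore contained in $E$, and $w(h,E)=0$
because $\varphi(k)=0$. This contradiction proves (\ref{eqn:on}),
which implies that
\begin{equation}\label{eqn:iso}
\|w\psi_T\|_\mu=\|w\psi_T\|_\nu\leq1\qquad\mbox{and}\qquad
\|\Lambda w\psi_T\|_\mu=\|\Lambda w\psi_T\|_\nu.
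\end{equation}

Next, let $\gamma_t:=\langle\psi_t,w\psi_t\rangle_\mu$, so that
$\gamma_0=1$. The operators $A_h$ commute with $w$, and multiplication
by $y_a^c$ is a unitary involution on $L^2(\mu)$. Hence
\begin{equation}\label{eqn:incr}
\gamma_{t+1}-\gamma_t=(1-p)\langle\psi_t,\delta_0\psi_t\rangle_\mu+
p\langle\psi_t,\delta_1\psi_t\rangle_\mu,
\end{equation}
where, with $D'$ as in (\ref{eqn:prime}),
\begin{align*}
\delta_0(h,a,c,D)&:=w((h,\star),D')-w(h,D)\\
\mbox{and}\qquad\delta_1(h,a,c,D)&:=w((h,a),D')-w(h,D).
\end{align*}
Fix $j\in\{0,1\}$. For each $(h,a,c)$, the sets $D$ with
$\delta_j\neq0$ can be divided into two collections, each of which
gives an orthonormal family in $L^2(\mu)$; this follows from
(\ref{eqn:on}), applied before and after the call. Consequently
\begin{equation}\label{eqn:two}
\|\zeta\|_\mu\leq\sqrt2\,\|\zeta\|_\nu
\end{equation}
whenever the coefficients of $\zeta$ vanish outside the support of
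$\delta_j$.

Write $\delta_j=\delta_j'+\delta_j''$, where $\delta_j'$ is supported
on the clashes and $\delta_j''$ on their complement. Since
$|\delta_j|\leq1$, the inequality (\ref{eqn:two}) gives
\begin{equation}\label{eqn:clash}
|\langle\psi_t,\delta_j'\psi_t\rangle_\mu|\leq
\sqrt{2\beta_t(\kappa)}.
\end{equation}

Now suppose that $\delta_j''(h,a,c,D)\neq0$ and let $B_i$ contain $a$.
The call affects no other block and there is no clash, so the pairs
before and after the call are both separated or both not. They must
both be separated, and the two minima must differ. As $\varphi=1$ on
$[0,r]$, it follows that $B_i$ is hidden and $|D\cap B_i|\geq r$.
Furthermore,
\[
|\delta_0''|\leq1/(k-r)\qquad\mbox{and}\qquad|\delta_1''|\leq1.
\]
Let $C$ be the cell of $\mu$ which contains $B_i$. Its other blocks
are inactive, so $C$ is hidden. Every non-empty element of $Z_C$
contains one of these other blocks, so
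$\ell_C(D)=|D\cap B_i|\geq r$.

Thus $\|\delta_j''\psi_t\|_\nu\leq
\max|\delta_j''|\sqrt{\omega_t^\nu}$ and, as an element of
$\hilk_t^\mu$, the vector $\delta_j''\psi_t$ is supported on the event
which defines $\omega_t^\mu$. By (\ref{eqn:two}),
\begin{equation}\label{eqn:both}
|\langle\psi_t,\delta_j''\psi_t\rangle_\mu|\leq
\sqrt2\max|\delta_j''|\sqrt{\omega_t^\mu\omega_t^\nu}.
\end{equation}
The Cauchy--Schwarz inequality and (\ref{eqn:sum}), applied to both
measures, show that
$\sum_{t<T}\sqrt{\omega_t^\mu\omega_t^\nu}\leq T/(p\tau_r)$. Summing
(\ref{eqn:incr}) and using (\ref{eqn:clash}) and (\ref{eqn:both}), we
obtain $|1-\gamma_T|\leq\Delta$.

Finally, (\ref{eqn:iso}) implies that
$\|\psi_T-w\psi_T\|_\mu^2\leq2-2\,\mathrm{Re}\,\gamma_T\leq2\Delta$
and, since $(1-w)^2\leq1-w^2$,
\[
\|\psi_T-w\psi_T\|_\nu^2\leq1-\|w\psi_T\|_\mu^2\leq1-|\gamma_T|^2\leq
2\Delta.
\]
The result follows from the last identity in (\ref{eqn:iso}) and the
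triangle inequality.
\end{proof}

\begin{defn}
Let $m\geq1$ and $I=\{0,1\}\times\F_2^{2m}$, and regard
$x\in\{\pm1\}^I$ as a pair of functions $(g_0,g_1)$ on $\F_2^{2m}$.
Let
\[
\widehat{g}(z):=2^{-m}\sum_{z'}(-1)^{z\cdot z'}g(z').
\]
The \emph{extremal Forrelation} function $F_m$ is defined on those
pairs such that $g_1=b\,\widehat{g_0}$ for some $b\in\{\pm1\}$, and
its value is $b$.
\end{defn}

One noiseless query computes $F_m$ exactly: prepare the normalisation
of $\sum_{j,z}g_j(z)\ket{j,z}$, apply the Hadamard transform to $z$
when $j=0$ and measure the first qubit in the Hadamard basis. The
instances in the next lemma are built from Maiorana--McFarland bent
functions, following Girish and Servedio \cite{GiS25}.

\begin{lem}\label{lem:bent}
There is a random triple $(\kappa,\sigma^{+1},\sigma^{-1})$ such that
\begin{enumerate}
\item[(i)] $F_m(x)=b$ whenever $x_i=\sigma_i^b\eta(\kappa(i))$ for all
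$i\in I$, for any signs $\eta$, and
\item[(ii)] $\Prb(\kappa(i)=\kappa(j))\leq2^{-m}$ for all distinct
$i$,~$j\in I$.
\end{enumerate}
\end{lem}
\begin{proof}
Choose an invertible $2m\times2m$ matrix $\Gamma$ over $\F_2$ and a
vector $z_0\in\F_2^{2m}$, uniformly and independently. Given $z$,
define $u$, $v$, $u'$, $v'\in\F_2^m$ by $\Gamma(z+z_0)=(u,v)$ and
$(\Gamma^{\mathsf T})^{-1}z=(u',v')$, and let
\[
\kappa(0,z):=v,\quad\sigma^b_{(0,z)}:=(-1)^{u\cdot v},\quad
\kappa(1,z):=u',\quad\sigma^b_{(1,z)}:=b(-1)^{z_0\cdot z+u'\cdot v'}.
\]
If $x=(g_0,g_1)$ is as in (i) then a change of variables shows that
\[
\widehat{g_0}(z)=(-1)^{z_0\cdot z}2^{-m}\sum_{u,v\in\F_2^m}\eta(v)
(-1)^{u\cdot v+u\cdot u'+v\cdot v'}=
(-1)^{z_0\cdot z+u'\cdot v'}\eta(u')=b\,g_1(z).
\]
If $z\neq z'$ then each of $\Gamma(z+z')$ and
$(\Gamma^{\mathsf T})^{-1}(z+z')$ is a uniform non-zero vector, and a
given half of such a vector vanishes with probability
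$(2^m-1)/(2^{2m}-1)\leq2^{-m}$. This proves (ii) when $i$ and $j$ have
the same first coordinate. For the remaining case, note that, given
$\Gamma$, the colour $\kappa(1,z')$ is fixed and $\kappa(0,z)$ is
uniform.
\end{proof}

\begin{thm}\label{thm:main}
Let $0<p\leq1/2$ and $q\geq1$. There is a partial Boolean function $f$
of at most $8q\tau_q^6$ bits which is computed exactly by $q$
noiseless queries and is such that $Q_p(f)\geq\tau_q/20000$.
Consequently,
\[
\frac{\tau_q}{20000}\leq\max\{Q_p(f):Q(f)\leq q\}\leq50\tau_q.
\]
\end{thm}
\begin{proof}
Let $m:=\lceil3\log_2\tau_q\rceil$ and $f:=F_m\circ\XOR_q$. This has
$2^{2m+1}q\leq8q\tau_q^6$ input bits and an exact $q$-query algorithm.
By Proposition~\ref{prp:restart}, only the lower bound remains to be
proved. Let a $T$-query noisy algorithm compute $f$, and put
$s:=\lceil1/p\rceil$.

Suppose first that $q<2s$. As in \cite{BBC01}, the probability of
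acceptance is a polynomial in $y$ of degree at most $2T$. If $2T<q$
then none of its monomials contains a block, so its mean under $\mu_x$
does not depend on $x$, which is impossible. Hence
$T\geq q/2\geq\tau_q/128$, by (\ref{eqn:small}).

Now suppose that $q\geq2s$; we may assume that $T\leq\tau_q$. Let
$r:=q-s$ and take $(\kappa,\sigma^{+1},\sigma^{-1})$ from
Lemma~\ref{lem:bent}. The algorithm accepts with probability at least
$2/3$ under one of the measures $\mu_{\kappa,\sigma^{\pm1}}$ and at
most $1/3$ under the other. Comparing each with $\nu$, by
Proposition~\ref{prp:couple} with $k=q$, shows that
\[
\sqrt{2/3}-\sqrt{1/3}\leq2\sqrt{8\Delta},
\]
so $\Delta>1/600$ for every value of the triple.

The measure $\Prb_t^\nu$ does not depend on $\kappa$, and at most $t$
blocks are active under it. By Lemma~\ref{lem:bent}(ii), the mean of
$\beta_t(\kappa)$ is therefore at most $t2^{-m}\leq T\tau_q^{-3}$.
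Since $ps\geq1$ and $\tau_q\leq9\tau_r$, by (\ref{eqn:large}),
averaging (\ref{eqn:Delta}) over $\kappa$ gives
\[
\frac1{600}<\sqrt2\Bigl(\frac{18T}{\tau_q}+
\Bigl(\frac{T}{\tau_q}\Bigr)^{3/2}\Bigr)\leq\frac{27T}{\tau_q}.
\]
Thus $T>\tau_q/16200$.
\end{proof}

\begin{rem}
Since $e^{pq}\leq\tau_q\leq q\,4^{pq}$, all $q$-query algorithms can
be protected at a cost polynomial in $q$ if and only if
$p=O((\log q)/q)$. In particular, there is no positive threshold. The
theorem concerns a fixed oracle; it does not apply to schemes which
rewrite the stored data or encode them in advance.
\end{rem}

\begin{rem}
If dephasing or depolarising faults are not reported then restarting
is not possible, but the exponent is still of order $pq$. The lower
bound persists, by Remark~\ref{rmk:models}. For the upper bound, if
$\mathcal{D}$ is an idempotent channel then
$(1-p)\mathrm{id}+p\mathcal{D}$ has inverse
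$(\mathrm{id}-p\mathcal{D})/(1-p)$. Probabilistic error cancellation
\cite{TBG17} therefore estimates the noiseless probability of
acceptance to constant accuracy with
$O\bigl(q((1+p)/(1-p))^{2q}\bigr)$ calls.
\end{rem}

\section{Parities and classical simulation}\label{sec:par}

\begin{thm}\label{thm:lift}
Let $f$ be a non-constant partial Boolean function, let $k\geq3$ and
let $r:=\lceil k/2\rceil-1$. Then
\[
\frac1{100}\min\Bigl\{\frac{R(f)}{p},\tau_r^{1/3}\Bigr\}\leq
Q_p(f\circ\XOR_k)\leq kR(f).
\]
In particular, $Q_p(f\circ\XOR_k)\geq R(f)/(100p)$ whenever
$k\geq2+(6/p)\log(R(f)/p)$.
\end{thm}
\begin{proof}
A query to a definite address is unharmed by a fault, which gives the
upper bound. For the lower bound, let a $T$-query noisy algorithm
compute $f\circ\XOR_k$ and suppose that $T\leq\tau_r^{1/3}/100$. We
construct a randomised algorithm for $f$.

Let $\xi_0:=\psi_0$, and obtain $\xi_{t+1}(h,e)$ from
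$A_{(h,e)}K_e\xi_t(h)$ by deleting each monomial which has at least
$r$ variables in some block that is hidden for $(h,e)$. These
polynomials do not depend on $x$. Even before the deletion, every
monomial has at most $r$ variables in each hidden block. Since $2r<k$,
this has two consequences.
\begin{enumerate}
\item[(a)] Inner products of these monomials in $L^2(\mu_x)$ depend
only on those $x_i$ for which $B_i$ is exposed.
\item[(b)] In $\hilk_{t+1}^{\mu_x}$, the deletion agrees with the
orthogonal projection $\Pi$ onto the configurations in which every
hidden block has level less than $r$.
\end{enumerate}
By (b), the difference $\psi_{t+1}-\xi_{t+1}$ is the sum of
$(1-\Pi)\psi_{t+1}$ and the image of $\psi_t-\xi_t$ under a
contraction. Hence (\ref{eqn:tail}) gives
\begin{equation}\label{eqn:trunc}
\|\psi_T-\xi_T\|_{\mu_x}\leq\sum_{t=1}^T\|(1-\Pi)\psi_t\|_{\mu_x}\leq
\sqrt{T^3/\tau_r}\leq1/100.
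\end{equation}

The classical algorithm generates a history, one outcome at a time,
and queries $x_i$ when $B_i$ becomes exposed. From the history $h$ it
moves to $(h,e)$ with probability
\[
\|\xi_{t+1}(h,e)\|_{\mu_x}^2\big/\|\xi_t(h)\|_{\mu_x}^2.
\]
These numbers sum to at most one, by (b), and with the remaining
probability it gives up. They can be computed from the bits already
queried. For $e=\star$ this is immediate from (a). For $e=a$ nothing
is deleted, as the only block affected is now exposed, so the
numerator equals $p\|P_a\xi_t(h)\|_{\mu_x}^2$ and (a) applies again.
This formula also shows that each step produces a fault with
probability $p$, so at most $pT$ queries are made on average. After
$T$ steps the algorithm accepts with probability
$\|\Lambda_h\xi_T(h)\|_{\mu_x}^2/\|\xi_T(h)\|_{\mu_x}^2$ and rejects
otherwise.

The overall probabilities of acceptance and rejection are
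$\|\Lambda\xi_T\|_{\mu_x}^2$ and $\|(1-\Lambda)\xi_T\|_{\mu_x}^2$. By
(\ref{eqn:trunc}), the answer is $f(x)$ with probability at least
$(\sqrt{2/3}-1/100)^2>0.65$. If the algorithm gives up rather than
make more than $20pT$ queries then this probability is still at least
$0.6$, and the majority of five runs is correct with probability
greater than $2/3$. Thus $R(f)\leq100pT$.

For the final claim, the hypothesis on $k$ implies that
$r\geq(3/p)\log(R(f)/p)$, so
$\tau_r^{1/3}\geq e^{pr/3}\geq R(f)/p$.
\end{proof}

\begin{exmp}
Fix $p$ and $\delta>0$. Bansal and Sinha \cite{BaS21} and Sherstov,
Storozhenko and Wu \cite{SSW21} constructed partial functions $f$ of
$N$ bits with $Q(f)=O(1)$ and $R(f)=\Omega(N^{1-\delta/2})$. By
(\ref{eqn:comp}) and Theorem~\ref{thm:lift}, composition with a parity
of length $k=O(\log N)$ gives functions of $n=kN$ bits with
\[
Q=O(\log n)\qquad\mbox{and}\qquad Q_p=\Omega(n^{1-\delta}).
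\]
No function of $n$ bits has $Q_p>n$. The same papers give total
functions with $R\geq Q^{3-o(1)}$. Composition with parity preserves
totality, so there are total functions with $Q_p\geq Q^{3-o(1)}$; the
gap for search is quadratic.
\end{exmp}

\section{Randomly named graphs}\label{sec:gra}

\begin{defn}
Let $G$ be a finite connected simple graph with vertex set $V$, a root
$o$ and degrees at most $d$, where $d\geq2$. The closed ball with
centre $v$ and radius $r$ is denoted by $B(v,r)$. Let $\Sigma$ be a
finite set of strings which contains the zero string. A \emph{naming}
is an injection from $V$ to $\Sigma$ which sends $o$ to $0$.

The graph oracle acts by
$\ket{a,z}\mapsto\ket{a,z\oplus\mathrm{adj}(a)}$, where
$\mathrm{adj}(a)$ is a non-zero encoding of the sorted list of names
of the neighbours of the vertex named $a$, and is zero if there is no
such vertex. Noisy calls are defined by (\ref{eqn:kraus}), with this
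operator in place of $O_y$. The final measurement of an algorithm may
now have any finite set of outcomes.
\end{defn}

\begin{notation}
Fix an integer $L\geq1$. Given a set $S\subseteq V$ which contains
$o$, a vertex is \emph{near} if its distance from $S$ is less than
$L$, and \emph{far} otherwise. For $D\subseteq V$, let $\rho(D,S)$ be
the smaller of $\tau_L$ and
\[
\min\Bigl\{\sum_j\tau_{r_j}:D\subseteq\bigcup_jB(s_j,r_j),\
s_j\in S,\ r_j\geq0\Bigr\}.
\]
This is increasing in $D$, it depends on $D$ only through
$D\setminus S$, because $\tau_0=0$, and it equals $\tau_L$ if $D$
contains a far vertex.
\end{notation}

\begin{lem}\label{lem:cover}
If $D\subseteq V$, $v\in V$ and $S':=S\cup B(v,2L)$ then
\[
(1-p)\rho(D\cup B(v,1),S)+p\rho(D,S')\leq\rho(D\cup\{v\},S)+1.
\]
\end{lem}
\begin{proof}
This is clear if $\rho(D\cup\{v\},S)=\tau_L$. Otherwise, take an
optimal cover of $D\cup\{v\}$, let $B(s,r)$ be one of its balls which
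contains $v$ and let $\rho_0$ be the total cost of the others. Note
that $r<L$. Increasing $r$ by one shows that
$\rho(D\cup B(v,1),S)\leq\rho_0+\tau_{r+1}$. Since
$B(s,r)\subseteq B(v,2L)$, we also have $\rho(D,S')\leq\rho_0$. The
claim follows from (\ref{eqn:rec}).
\end{proof}

\begin{thm}\label{thm:graph}
For every $T$-query noisy algorithm and all integers $L\geq1$ and
$d\geq2$, there is a randomised classical algorithm which makes at
most $(T+1)d^{3L}$ queries and has the following property. Let $G$
have degrees at most $d$, let $M$ be a positive integer such that
$|\Sigma|-1\geq M(|V|-1)$, and let the naming be uniformly random.
Then the joint laws of the naming and the output for the two
algorithms differ in total variation by at most
\begin{equation}\label{eqn:tv}
\Bigl(\frac{8T^3}{\tau_L}+\frac{32T^3}{\sqrt M}\Bigr)^{1/2}.
\end{equation}
\end{thm}
\begin{proof}
Attach to each run a set $S$, which is initially $\{o\}$ and is
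replaced by $S\cup B(v,2L)$ after each fault at the name of a near
vertex $v$. The \emph{modified process} is obtained by letting the
oracle act as the identity at the names of those vertices which are
currently far.

A classical algorithm can sample the modified process exactly, by
storing the state vector, provided it knows the names and neighbours
of the near vertices. These form the union of $B(o,L-1)$ and at most
$T$ balls $B(v,3L-1)$, each with a centre whose name is known. Each
ball can be read by breadth-first search with at most $d^{3L}$
queries. It remains to compare the modified process with the original
one.

Generate the naming as follows. Choose disjoint sets
$\Sigma_v\subseteq\Sigma\setminus\{0\}$ of size $M$, one for each
$v\neq o$, uniformly at random, and let $\Sigma_o:=\{0\}$. Then choose
the name of each $v$ independently and uniformly from $\Sigma_v$. The
naming is uniform, by symmetry, and it suffices to prove the bound for
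each fixed choice of the sets $\Sigma_v$.

States are now vector-valued elements of
$\bigotimes_vL^2(\Sigma_v)$. Let $E_v$ be the projection which
averages over the name of $v$, and let
\[
\Pi_D:=\prod_{v\in D}(1-E_v)\prod_{v\notin D}E_v\qquad(D\subseteq V)
\]
be the projections which give the chaos decomposition. For
$a\in\Sigma_v$, let $N_a$ be multiplication by the indicator of the
event that $v$ is named $a$, and let $N_a:=0$ for all other addresses.
Then
\begin{equation}\label{eqn:guess}
\|N_aE_v\|=M^{-1/2}\qquad\mbox{if }a\in\Sigma_v\mbox{ and }v\neq o.
\end{equation}
Refine the history by recording, with each fault at $a$, the value of
$N_a$. This extra bit is not shown to the algorithm. It is a function
of the naming, so the joint law of naming and output is unchanged, and
$S$ is a function of the refined history. Let $\psi_t$ and $\psi_t'$
be the states of the original and modified processes, in the direct
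sum over refined histories.

For $Y\subseteq V$ define
\[
\Psi_S^Y:=\sum_{D\subseteq V}\rho(D\cup Y,S)\Pi_D,
\]
which acts trivially on the tensor factors indexed by $Y\cup S$. Let
$\Psi$ act as $\Psi_S^\emptyset$ on the summand for each history. We
claim that
\begin{equation}\label{eqn:gdrift}
\langle\psi_{t+1},\Psi\psi_{t+1}\rangle\leq
\langle\psi_t,\Psi\psi_t\rangle+1+4\epsilon,\qquad
\mbox{where }\epsilon:=\tau_L/\sqrt M.
\end{equation}

As $\Psi$ commutes with the operators $A_h$ and $P_a$, it is enough to
consider one history and one address $a$. If $a$ lies in none of the
sets $\Sigma_v$ then the call has no effect, so suppose that
$a\in\Sigma_v$ and write $N:=N_a$. At this address the oracle is
$U=1-N+NW$. Here the unitary operator $W$ adds the list of names of
the neighbours of $v$ to the answer register; it involves only the
factors indexed by these neighbours, and commutes with $N$. Let
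$S':=S\cup B(v,2L)$ if $v$ is near and $S':=S$ if $v$ is far. The mean
of the potential after the call is the mean beforehand of
\[
\widetilde\Psi:=(1-p)U^*\Psi U+p(1-N)\Psi(1-N)+
pNW^*\Psi_{S'}^\emptyset WN.
\]

Write $\Psi=\Theta-\Xi$, where $\Theta:=\Psi_S^{\{v\}}$ commutes with
$N$. Then $\Xi=\Xi E_v$ and $0\leq\Xi\leq\tau_L$, with $\Xi=0$ if
$v=o$, so $\|\Xi N\|\leq\epsilon$ by (\ref{eqn:guess}). Since
$U-1=N(W-1)$, it follows that
\[
\|U^*\Xi U-\Xi\|\leq4\epsilon\qquad\mbox{and}\qquad
\|(1-N)\Xi(1-N)-\Xi\|\leq2\epsilon.
\]
Therefore
\begin{equation}\label{eqn:heis}
\widetilde\Psi\leq(1-N)\Theta+
NW^*\bigl((1-p)\Theta+p\Psi_{S'}^\emptyset\bigr)WN-\Xi+4\epsilon.
\end{equation}
Moreover,
\[
W^*\bigl((1-p)\Theta+p\Psi_{S'}^\emptyset\bigr)W\leq\Theta+1.
\]
If $v$ is far, this holds because $\Theta=\tau_L$. If $v$ is near then
$\Theta\leq\Psi_S^{B(v,1)}$, and both $\Psi_S^{B(v,1)}$ and
$\Psi_{S'}^\emptyset$ commute with $W$, so it follows from
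Lemma~\ref{lem:cover}. Substitution in (\ref{eqn:heis}) gives
$\widetilde\Psi\leq\Psi+1+4\epsilon$, which proves (\ref{eqn:gdrift}).

On the summand for each history, define the projections
\[
F:=\sum_{v\textrm{ far}}\ \sum_{a\in\Sigma_v}P_aN_a\qquad\mbox{and}
\qquad F':=\sum_{v\textrm{ far}}\ \sum_{a\in\Sigma_v}P_a(1-E_v).
\]
Then $\tau_LF'\leq\Psi$, and $\|F(1-F')\|\leq M^{-1/2}$ by
(\ref{eqn:guess}). As $\Psi\psi_0=0$, the inequality
(\ref{eqn:gdrift}) implies that, for all $t<T$,
\[
\|F\psi_t\|^2\leq2\|F'\psi_t\|^2+\frac2M\leq
\frac{2t}{\tau_L}+\frac{8t}{\sqrt M}+\frac2M\leq
\frac{2T}{\tau_L}+\frac{8T}{\sqrt M}.
\]
The isometries which perform one step of the two processes agree on
the kernel of $F$. Hence
$\|\psi_T-\psi_T'\|\leq2\sum_{t<T}\|F\psi_t\|$, which is at most
(\ref{eqn:tv}). The distance between two unit vectors bounds the total
variation between the laws of any measurement made on them, so the
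proof is complete.
\end{proof}

\begin{rem}\label{rmk:poly}
Let $T\geq1$ and $L:=\lceil p^{-1}\log(800T^3)\rceil$, so that
$\tau_L\geq800T^3$. If $\sqrt M\geq1600T^3$ then (\ref{eqn:tv}) is
less than $1/5$, and the simulation makes at most
$(2T)^{C(\log d)/p}$ queries, where $C$ is an absolute constant. For
fixed $p$ and $d$ this is polynomial in $T$.
\end{rem}

\begin{defn}
A \emph{welded tree} of height $n$ consists of two complete binary
trees of height $n$, together with a cycle through all their leaves
which alternates between the two trees. The root of the first tree is
$o$, that of the second is the \emph{exit}, and the names are strings
of $2n$ bits. Let $\mathrm{WT}_p(n)$ be the least number of noisy
queries with which the name of the exit can be found with probability
at least $2/3$, for every cycle and every naming.
\end{defn}

Two facts about this problem are required. If the cycle and the naming
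are uniformly random then a classical algorithm which makes at most
$2^{n/6}$ queries finds the exit with probability at most
$4\cdot2^{-n/6}$ \cite[Theorem~9]{CCD03}. A noiseless quantum
algorithm finds it with bounded error in $O(n)$ queries \cite{JeZ23}.

\begin{thm}\label{thm:weld}
There are absolute constants $c$,~$C>0$ such that
\[
2^{cpn-1}\leq\mathrm{WT}_p(n)\leq Cn\,2^{Cpn}\qquad
\forall\,n\geq2,\ 0<p\leq1/2.
\]
In particular, polynomially many queries suffice if and only if
$p=O((\log n)/n)$.
\end{thm}
\begin{proof}
For the upper bound, restart the algorithm of \cite{JeZ23} after each
fault, as in Proposition~\ref{prp:restart}, and use the inequality
$\tau_q\leq q\,4^{pq}$.

For the lower bound, let $T:=\mathrm{WT}_p(n)\geq1$. By making $c$
small, we may assume that $n$ is large and $T\leq2^{n/7}$. There are
$2^{n+2}-2$ vertices, so Theorem~\ref{thm:graph} applies with $d=3$
and $M=2^{n-2}$, and $\sqrt M\geq1600T^3$ for large $n$. By
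Remark~\ref{rmk:poly}, a classical algorithm finds the exit with
probability at least $2/3-1/5>4\cdot2^{-n/6}$. It makes at most
$(2T)^{C'/p}$ queries, including a final query to its answer, where
$C'$ is an absolute constant. Hence $(2T)^{C'/p}>2^{n/6}$, as
required.
\end{proof}

\appendix

\section{Waiting times}\label{apx:tau}

The mean waiting time $m_s$ for $s$ consecutive successes satisfies
$m_0=0$ and $m_{s+1}=m_s+1+pm_{s+1}$. This is (\ref{eqn:rec}), so
$m_s=\tau_s$.

Let $\lambda:=1/(1-p)$. The function $p\mapsto\lambda^{1/p}$ increases
from $e$ to $4$ as $p$ increases from $0$ to $1/2$, so
\[
e^{pq}\leq\lambda^q\leq\tau_q\leq q\lambda^q\leq q\,4^{pq}\qquad
\forall\,q\geq1.
\]
If $s:=\lceil1/p\rceil$ then $\lambda^s\leq\lambda^{1+1/p}\leq8$,
whence
\begin{equation}\label{eqn:small}
\tau_q\leq q\lambda^{2s}\leq64q\qquad\mbox{if }q<2s
\end{equation}
and
\begin{equation}\label{eqn:large}
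\tau_q=\tau_s+\lambda^s\tau_{q-s}\leq9\tau_{q-s}\qquad
\mbox{if }q\geq2s.
\end{equation}

\end{document}
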